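# K-stability of the moduli space of rank two bundles of odd degree on every curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of stable rank two bundles with fixed determinant of odd degree is K-stable for every smooth complex projective curve of genus at least two. In genus at least three this was known only for a general curve.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Let $M$ be the moduli space of stable rank two bundles on $C$ with fixed determinant of odd degree. It is a Fano manifold of dimension $n=3g-3$, with $\operatorname{Pic}M=\mathbb ZL$, $-K_M=2L$ and $H^0(T_M)=0$ [DN, NR].

Xu and Zhuang [XZ, Problem 9(1)] ask for a proof that the moduli spaces of bundles with fixed determinant are K-stable for *every* curve. For $M$, the best previous results known to me are the following.

* For $g=2$, $M$ is an intersection of two quadrics, and is K-stable by Arezzo–Ghigi–Pirola [AGP].
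* Keller (2024; see [XZ, WW]) proved that $M$ is K-stable for a *general* curve of each genus.
* For every curve, $T_M$ is slope stable. This consequence of K-stability is due to Hwang, and to Wang–Wen [WW] in all ranks and degrees.

We solve the problem in rank two and odd degree. Higher rank and even degree are not treated.

**Theorem 1.** *For every $C$, the manifold $M$ is K-stable, and hence admits a Kähler–Einstein metric. Moreover, if $g\ge3$, then Tian's invariant is $\alpha(M)=1/2$, and every prime divisor $F$ over $M$, with log discrepancy $a$, satisfies*
$$\operatorname{vol}(L-tF)+\operatorname{vol}(L-(a-t)F)\le L^n\qquad(0\le t\le a).\tag{1}$$

**Method.** Cheltsov and Shramov [CS] exclude a bad invariant centre by playing its geometry against the representation theory of a finite group. The centre is not a point because there are no short orbits. It is not a divisor because there are no semi-invariants of low degree. In the intermediate dimensions, a Hilbert function grows at an impossible rate.

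In §7 we follow this scheme for $G=\operatorname{Pic}^0(C)[2]$. Hecke transformations turn an invariant destabilizing centre into a divisor. The absence of invariant theta divisors then forces a growth rate which is possible only for a fixed point.

The Nadel vanishing used in [CS] does not suffice here. We replace it by a duality in characteristic $p$ (Theorem 3), related to the duality behind Pande's Frobenius $\alpha$-invariant [Pa]. Its proof uses a characteristic $p$ version of the Hecke operators of Etingof–Frenkel–Kazhdan [EFK].

## 2. Set-up

From now on $g\ge3$, and $K=\omega_C$. Let $\mathrm{Bun}=\mathrm{Bun}^0\sqcup\mathrm{Bun}^1$ be the stack of $\mathbb P^1$-bundles on $C$, split by parity, and let $\omega$ be its canonical bundle. The stable locus in $\mathrm{Bun}^1$ is $[M/G]$. Stable $\mathbb P^1$-bundles without automorphisms form a smooth open subscheme $B\subset\mathrm{Bun}$, whose complement has codimension at least two.

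We spread out our data over a finitely generated subring of $\mathbb C$, enlarged finitely many times, and reduce to $k=\overline{\mathbb F}_p$ for large primes $p\equiv1\pmod4$. Sections 3–6 take place over $k$. Constants in $O(\cdot)$ are independent of $p$. We write $\mathrm{Fr}:C\to C'$ for the relative Frobenius, and $\partial^{(i)}$ for divided derivatives.

For a smooth morphism $X\to S$ with relative étale coordinates $y_1,\dots,y_d$, the Cartier operator gives the coordinate-independent *trace*
$$\tau_{X/S}:\omega_{X/S}^{1-p}\to\mathcal O_X,\qquad f\,(dy)^{1-p}\mapsto\partial_1^{(p-1)}\cdots\partial_d^{(p-1)}f .$$
It kills exact forms and is linear over $\mathcal O_S$ and over $p$-th powers. It can therefore be twisted by line bundles from $S$ and by $p$-th powers of line bundles. For proper morphisms with connected fibres it takes global sections to sections on $S$, and it is transitive.

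**Lemma 2.** *Let $F$ be a prime divisor over $M$ with log discrepancy $a$. If $\sigma\in H^0(\omega_M^{1-p})$ and $\operatorname{ord}_F\sigma>(p-1)a$, then $\tau_M(\sigma)=0$.*

*Proof.* On a model $Y$ containing $F$, the section $\sigma$ of $\omega_Y^{1-p}$ has order $\operatorname{ord}_F\sigma-(p-1)(a-1)\ge p$ along $F$. So the constant $\tau_M(\sigma)$ vanishes on $F$. ∎

Put
$$\mathcal L=\omega^{(1-p)/2},\qquad N=K^{(p-1)/2},\qquad V^i=H^0(\mathrm{Bun}^i,\mathcal L).$$
The space $V=V^1=H^0(M,L^{p-1})^G$ carries the symmetric form $\langle s,t\rangle=\tau_M(st)$.

**Theorem 3.** *The radical of this form has dimension $O(p^{\,n-1/n})$.*

## 3. The Hecke operator

Let $\pi:\mathcal H\to C\times\mathrm{Bun}$ be the universal $\mathbb P^1$-bundle. Elementary transformation is an involution of $\mathcal H$ over $C$. Composing it with $\pi$ gives a second $\mathbb P^1$-bundle $\pi':\mathcal H\to C\times\mathrm{Bun}$, and $\omega_\pi\otimes\omega_{\pi'}\cong K$. Computing $\omega_{\mathcal H}$ in two ways gives
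$$\pi^*\omega\cong\pi'^*\omega\otimes\omega_{\pi'}^2\otimes K^{-1},\qquad\text{hence}\qquad \pi^*\mathcal L\cong\omega_{\pi'}^{1-p}\otimes\pi'^*(N\boxtimes\mathcal L).\tag{2}$$
Define
$$T:V^i\to H^0(N)\otimes V^{1-i},\qquad Ts=\tau_{\pi'}(\pi^*s).$$
We write $T(x)$ for its value at $x\in C$ in a local frame of $N$.

*The operators $T(x)$ commute.* Indeed, over $C^2\setminus\Delta$ the two orders of composition give the same correspondence. The two composites of the first isomorphism in (2) differ by a unit on it. This unit is constant, because functions on each $\mathrm{Bun}^i$ and units on $C^2\setminus\Delta$ are constant. Exchanging the two points inverts it, so it is $\pm1$. Since $(p-1)/2$ is even, the sign disappears for $\mathcal L$.

Thus the coefficients of $T$ generate a commutative algebra $\mathbb T\subset\operatorname{End}(V^0\oplus V^1)$.

**Proposition 4.** *$T$ is injective on $V$.*

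This is where odd degree is essential. Let $\Lambda$ be a line bundle of odd degree $d$, large compared with $p$ and $g$. Put $W=H^1(\Lambda^{-1})$. For $x\in C$, let $w_x$ span the kernel of $W\to H^1(\Lambda^{-1}(x))$, and let $\partial_x$ be the derivative along $w_x$. The vectors $w_x$ span $W$. Let $\mathfrak n\subset k[W]$ be the ideal generated by the $p$-th powers of linear forms.

The next lemma uses restriction to diagonals, in the manner of Feigin–Stoyanovsky.

**Lemma 5.** *Let $1\le r\le p-2$. If $0\ne f\in k[W]/\mathfrak n$ is homogeneous of degree $l$ and $\partial_x^{r+1}f=0$ for all $x$, then $2l\le rd$.*

*Proof.* The expression $\Phi(x_1,\dots,x_l)=\partial_{x_1}\cdots\partial_{x_l}f$ is a nonzero symmetric section of $(K\Lambda)^{\boxtimes l}$. It vanishes whenever $r+1$ points coincide. Write $x^i$ for $x$ repeated $i$ times. We use the following observation.

(∗) If $i+1<p$ and a symmetric $\Phi$ satisfies $\Phi(x^{i+1},\dots)\equiv0$, then $\Phi(x^i,z,\dots)$ vanishes twice along $z=x$.

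This follows by differentiating the identity in $x$.

First we prove a crude bound. For a nonzero symmetric section in $l\ge1$ variables of any line bundle of degree $\delta$, vanishing when $r+1$ points coincide, we have $2l\le r(\delta+2)$. To see this, take $i\le r$ maximal with $\Phi(x^i,\dots)\not\equiv0$. If $i=l$, use $\delta\ge0$. Otherwise fix a general $x$. By (∗) we get a section of the same kind in $l-i$ variables, for a line bundle of degree $\delta-2$, and we conclude by induction.

Now put $\delta=d+2g-2$ and suppose $2l>rd$. Take $m$ maximal with
$$\Psi=\Phi(x_1^r,\dots,x_m^r,y_1,\dots,y_b)\not\equiv0,\qquad l=rm+b .$$
The crude bound in the variables $y$ gives $2b\le(r-1)(\delta+2)$. Hence $m>2g$, as $d$ is large. By (∗), $\Psi$ vanishes to order $2r$ along $x_i=x_j$, and twice along $x_i=y_j$.

Fix general $y_j$, divide by the latter zeros, and restrict $\Psi$ to a general pencil in $C^{(m)}$. We get a nonzero section of degree $r\delta-2b$ on $\mathbb P^1$. It vanishes on $r$ times the branch divisor, which has degree $2m+2g-2$. Thus $r\delta-2b\ge r(2m+2g-2)$, that is, $rd\ge2l$. This is a contradiction. ∎

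*Proof of Proposition 4.* Extensions $0\to\mathcal O\to E\to\Lambda\to0$ give a dominant map $W\to\mathrm{Bun}^1$. The scaling weight of $\omega^{-1}$ is $h^1(\Lambda^{-1})+h^0(\Lambda)=2d$. So a nonzero $s\in V$ pulls back to a nonzero form of degree $d(p-1)$.

Along a line in direction $w_x$, the pullback of the extension to $\Lambda(-x)$ is constant, and the line is a fibre of $\pi'$ with one point removed. By (2), $\partial_x^{(i)}s=0$ for $i>2p-2$. If $Ts=0$, then also $\partial_x^{p-1}s=0$.

Let $s\in\mathfrak n^j\setminus\mathfrak n^{j+1}$. Its leading term lies in
$$\{f^p:\deg f=j\}\otimes(k[W]/\mathfrak n)_l,\qquad pj+l=d(p-1).$$
On the associated graded ring, $\partial_x$ acts on the second factor, and $\partial_x^{(ip)}$ acts on the first by $f^p\mapsto(\partial_x^{(i)}f)^p$.

Lemma 5 for the second factor gives $2l\le(p-2)d$. The first factor gives a nonzero $f$ of degree $j$ with $\partial_x^{(i)}f=0$ for all $x$ and all $i\ge2$. In a basis consisting of vectors $w_x$, this $f$ is multilinear, so $f\notin\mathfrak n$. Lemma 5 gives $2j\le d$, hence $2j\le d-1$. Therefore
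$$2d(p-1)=2pj+2l\le2d(p-1)-p,$$
a contradiction. ∎

## 4. The oper equation and its $p$-curvature

Let $t_1,\dots,t_n$ be a basis of $H^0(K^2)$. Put $\mathbb O=k[H_1,\dots,H_n]$ and $H(x)=h(x)+\sum t_i(x)H_i$, where $h$ is a projective connection. Primes denote derivatives in a local coordinate $x$.

The equation $f''=Hf$ for sections of $N$ defines the universal *oper*. This is a connection on the jet bundle $\mathcal J=J^1N$ over $C\times\operatorname{Spec}\mathbb O$. There is an exact sequence $0\to NK\to\mathcal J\to N\to0$, and $\det\mathcal J=K^p$ has its canonical connection.

Write $f^{(p)}=\gamma f+\beta f'$ for the formal consequence of the equation that expresses the $p$-th derivative. The $p$-curvature $\psi$ is horizontal and trace free, so in the frame $(f,f')$
$$\psi=-\begin{pmatrix}-\beta'/2&\beta\\ H\beta-\beta''/2&\beta'/2\end{pmatrix}.\tag{3}$$

**Proposition 6.** *For a suitable $h$, the $H_i$ act on $\mathcal L|_M$ as commuting $G$-invariant second order operators with algebraically independent symbols. Each differs from its adjoint by a constant. On $V$,*
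$$T''(x)=T(x)H(x),\qquad \beta(x)=\kappa\,T(x)^2\quad\text{for some }\kappa\in k^*.\tag{4}$$

The first identity is the analogue of the oper equation of Beilinson–Drinfeld and [EFK].

*Proof.* Work on the part of $\mathcal H$ pulled back to $C\times M$, and trivialize $K$ locally by $dx$. Let $\mathcal F$ be the relative tangent bundle of the map to $\mathrm{Bun}^0$, so that
$$0\to T_{\pi'}\to\mathcal F\to T_C\to0.$$
A local section $Y$ of $\mathcal F$ lifting $\partial/\partial x$ or $0$ acts on $\pi^*\mathcal L$ by a Lie derivative $\ell_Y$, through (2). This action commutes with $\tau_{\pi'}$. Let $d':T_{\pi'}\otimes\pi^*\mathcal L\to\pi^*\mathcal L$ be the exterior derivative along $\pi'$. For $u\in T_{\pi'}$ we have $\ell_u\sigma=d'(u\sigma)$, and $\tau_{\pi'}d'=0$. These operators are defined over $B$ and extend by Hartogs' theorem.

Let $\mathcal D$ be the sheaf on $C\times M$ of crystalline differential operators on $\mathcal L$ along $M$. Left composition with $d'$ is an injection $T_{\pi'}\otimes\pi^*\mathcal D\to\pi^*\mathcal D$, as one sees on symbols. Let $\mathcal Q$ be its cokernel. Since $T_{\pi'}\cong\omega_\pi$, we get an exact sequence of right $\mathcal D$-modules
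$$0\to\mathcal D\to\pi_*\mathcal Q\xrightarrow{\rho}\mathcal D\to0 .$$
Here $\rho$ takes the residue of a Čech cocycle along the fibre of $\pi$. Let $\delta$ be the image of $1$. Lifts of $\partial/\partial x$ induce an operator $\nabla$ on $\pi_*\mathcal Q$. Locally on $C\times M$, choose lifts $Y_0,Y_\infty$ on the two standard charts of the fibre. Put $u=Y_0-Y_\infty$ and $\bar Y=(Y_0+Y_\infty)/2$.

*Step 1: $\rho(\nabla\delta)$ is a nonzero constant $c$.* It equals $\operatorname{Res}u$, the fibrewise class of the extension $\mathcal F$. This is a global function on $C\times M$, hence constant.

A fibre of the map to $\mathrm{Bun}^0$ is described by the lattices $\lambda=\left(\begin{smallmatrix}z-x&y'\\0&1\end{smallmatrix}\right)$. Let $\varphi\in T_E^*M$ be a trace free Higgs field. Pairing $\varphi$ with $\lambda^{-1}\partial_{y'}\lambda$ and $\lambda^{-1}\partial_x\lambda$ gives $\varphi_{21}(x)$ and $-\varphi_{11}(x)$. Thus:

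(∗∗) At an eigenline of $\varphi(x)$, the covector $\varphi$ kills $T_{\pi'}$, and its value on a lift of $\partial/\partial x$ is the eigenvalue, up to a fixed sign.

If $c=0$, a lift exists along the whole fibre of $\pi$, and its image in $T_EM$ is constant. This contradicts (∗∗) when $\det\varphi(x)\ne0$, since the two eigenvalues are opposite.

*Step 2: $\rho(\nabla^2\delta)=0$.* We have $\ell_{Y_0}^2-\ell_{Y_\infty}^2=d'\circ(2u\,\ell_{\bar Y}+[\bar Y,u])$. So $\rho(\nabla^2\delta)$ has order at most one and is global along $M$. As $H^0(T_M)=0$, it is a function $h_1(x)$. For a local section $s$ of $\mathcal L$ on $M$, the Leibniz rule gives
$$h_1s^2=\operatorname{Res}\,\ell_{\bar Y}(us^2).$$
Up to powers of $dx$ and $p$-th powers, $us^2$ is a top form on $\mathcal H$. By the construction of (2), $\ell_{\bar Y}$ is its usual Lie derivative, so it is a divergence. The derivative along the fibre has residue zero. The derivative in $x$ has residue $\partial(cs^2)/\partial x=0$.

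Hence $h_1s^2$ is a divergence along $M$, and $h_1\tau_M(s^2)=0$. Taking for $s$ the $(p-1)/2$-th power of a product of local coordinates gives $h_1=0$.

*Step 3: the operators.* By Step 2, $\nabla^2\delta=\delta H(x)$ for a unique, hence $G$-invariant, operator $H(x)$ of order at most two. Applying this identity to $s\in V$ and taking $\tau_{\pi'}$ gives $T''=TH$.

The identity holds in every coordinate, so $H(x)$ transforms as a projective connection. It therefore has the form $h+\sum t_iH_i$. By (∗∗) its symbol is $-\det\varphi(x)$. So the symbols of the $H_i$ are Hitchin's Hamiltonians. These are independent and Poisson commute in characteristic zero [Hi], hence also for large $p$.

Since $\omega\otimes\mathcal L^{-1}=\mathcal L\otimes\omega^p$, formal adjoints act on $\mathcal L$, and they are adjoints for $\langle\,,\rangle$. The operator $H_i^*-H_i$ has order at most one, so it is constant. Hence $[H_i,H_j]$ is skew-adjoint of order at most two. It then has order at most one, so it is constant, so it is zero.

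*Step 4: the $p$-curvature.* We have $\nabla^p\delta=\delta\gamma+(\nabla\delta)\beta$, so $\rho(\nabla^p\delta)=c\beta$. Recall that the central crystalline operator $\iota(Y)=\ell_Y^p-\ell_{Y^{[p]}}$ is additive and $p$-linear in $Y$.

The fields $Y_0^{[p]}$ and $Y_\infty^{[p]}$ lie in $T_{\pi'}$. So $\nabla^p\delta$ is represented by $\iota(Y_0)$ and $\iota(Y_\infty)$, whose difference is $\iota(u)$. If $u=f\partial_{y'}$ locally, then
$$\iota(u)=f^p\partial_{y'}^p=d'\circ(f^p\partial_{y'}^{p-1}).$$
The last factor acts on sections as $-u^p\tau_{\pi'}$. For $s\in V$ we get
$$c\beta s=-\operatorname{Res}\big(u^p\,\pi'^*(Ts)\big).$$
Along a fibre of $\pi$, the section $\pi'^*(Ts)$ has the form $\sum_{j=0}^{2p-2}g_jy^j(dy)^{1-p}$. The residue is therefore $c^pg_{p-1}$, which is a fixed nonzero multiple of $T(x)^2s$. ∎

By (3) and (4), on $V$ we have
$$\psi=-\kappa\begin{pmatrix}-TT'&T^2\\-T'^2&TT'\end{pmatrix},\qquad\text{so}\quad\psi^2=0.\tag{5}$$

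## 5. A criterion for a submodule to be small

For an $\mathbb O$-submodule $R\subset V$, let $\mathbb O_R$ be the image of $\mathbb O$ in $\operatorname{End}R$. Let $(\psi)\subset\mathcal O_C\otimes\mathbb O_R$ be the ideal sheaf generated by the entries of $\psi$.

**Proposition 7.** *Fix $e\ge1$. Suppose that $b^e=0$ for every $b\in\mathbb O_R$ which is a section of $(\psi)$. Then $\dim R=O(p^{\,n-1/n})$.*

*Proof. Step 1: the Cartier transform.* We recall the square-zero case of the correspondence of Ogus–Vologodsky [OV], in the form given in [LSZ].

Fix a point $\infty\in C$ with coordinate $x$, and put $\zeta_2=x^{p-1}(dx)^{1-p}$ near $\infty$. The kernel of $\tau_C$ consists of exact forms, and $H^1(K^{-p}(2gp\infty))=0$. So there is $\zeta_1\in H^0(K^{1-p}(2gp\infty))$ with $\tau_C(\zeta_1)=1$. Near $\infty$ write $\zeta_1-\zeta_2=d\eta$, where $\eta$ has a pole of order at most $2gp$.

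Let $(E,\theta)$ be a Higgs bundle on $C'$ with $\theta^2=0$. Its transform is $\mathrm{Fr}^*E$ on $C\setminus\infty$, with the connection $\nabla^{\rm can}+\zeta_1\mathrm{Fr}^*\theta$. A section $w$ is declared regular at $\infty$ if $(1+\eta\,\mathrm{Fr}^*\theta)w$ is regular in $\mathrm{Fr}^*E$. The $p$-curvature is $-\mathrm{Fr}^*\theta$.

This is an exact equivalence onto connections with $\psi^2=0$, over any coefficient algebra. The inverse adds $\zeta_i\psi$ to the connection and applies Cartier descent. Horizontal sections correspond to sections of $E$ killed by $\theta$.

By (5), the oper over $\mathbb O_R$ is the transform of a family $(E,\theta)$ with $\det E=K_{C'}$ and $\operatorname{tr}\theta=0$. Its members are stable. Indeed, a horizontal line subbundle of $\mathcal J$ maps nontrivially to $N$, so it has degree less than $p(g-1)$.

*Step 2: a parameter scheme independent of $p$.* Over the base ring, take an affine étale cover $Z$, of finite type, of the stack of stable trace free rank two Higgs bundles with determinant $K$ and $\theta^2=0$. Two pieces of data on $Z$ will be used.

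* Let $b_1,\dots,b_r$ generate the ideal of functions on $Z$ which are sections of the ideal sheaf $(\theta)$ on $C\times Z$.
* Let $\mathcal C$ be the finite $\mathcal O(Z)$-module such that $\operatorname{Hom}(\mathcal C,Q)$ is the module of sections of $E\otimes Q$ killed by $\theta$, for all modules $Q$ (EGA III, 7.7.6).

Let $Z_1\subset Z$ be defined by $\operatorname{Ann}\mathcal C$ and the $b_i^e$. We claim that $\dim Z_1\le n-1$ in characteristic zero.

At a point of $Z_1$, the field $\theta$ vanishes somewhere and kills a nonzero section of $E$. This section saturates to $\mathcal O(D)$, where $0\le d=\deg D\le g-2$ by stability. The Higgs bundle is determined by $\mathcal O(D)$, by $\theta\in H^0(2D)$, and by an extension class in the space $H^1(K^{-1}(2D))$ of dimension $n-2d$. The last two data are not both zero, and they matter only up to a common scalar. So it suffices to show that the pairs $(\mathcal O(D),\theta)$ depend on at most $2d$ parameters.

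If $d=0$, then $\theta=0$. If $d\ge1$ and $h^0(2D)\le d$, the bound is clear. Otherwise, by Clifford's theorem, $h^0(2D)=d+1$ and $2D\sim d\,g^1_2$. There are then finitely many choices of $\mathcal O(D)$, and $d+1\le2d$. This proves the claim.

After enlarging the base ring, $\mathcal O(Z_1)$ is finite over a polynomial ring in $n-1$ variables. Now pass to the fibre corresponding to $C'$.

Since $\mathbb O_R$ is Artinian, our family gives a map $\operatorname{Spec}\mathbb O_R\to Z$. It kills the $b_i^e$ by hypothesis. For each functional $\lambda$ on $V^0$, the map $s\mapsto\lambda(Ts)$ is an $R^*$-valued solution of $f''=Hf$. So it is killed by $\operatorname{Ann}\mathcal C$. By Proposition 4, the coefficients of these solutions span $R^*$. Hence $\operatorname{Ann}\mathcal C$ maps to zero in $\mathbb O_R$, and our map factors through $Z_1$.

The map is a monomorphism. Indeed, an isomorphism between two opers over any coefficient ring preserves $NK$ and is a scalar on $N$. Being horizontal, it is that scalar, so the two equations coincide. Being finite, our map is a closed immersion.

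*Step 3: Bézout's theorem.* Write $E$ on $C\times Z$ as the kernel of a matrix
$$P:\mathcal O(l\infty)^{q}\to\mathcal O(l'\infty)^{q'},$$
by dualizing a presentation of $E^*$. Away from $\infty$, extend $\theta$ to a $q\times q$ matrix $\Theta$. These choices are made over the base ring.

A map from $NK$ to the transform of $(E,\theta)$ is a vector $w$ of sections of $(NK)^{-1}$, with poles of order $O(p)$ at $\infty$, subject to two conditions:

* $(\mathrm{Fr}^*P)w=0$;
* $(1+\eta\,\mathrm{Fr}^*\Theta)w$ has a pole of order at most $lp$.

This is a linear system in $O(p)$ unknowns, whose coefficients are functions of bounded degree on $Z$. Its minors of size equal to the number of unknowns have degree $O(p)$. They define a subscheme $Z_2\subset Z_1$. It contains $\operatorname{Spec}\mathbb O_R$, because $NK\subset\mathcal J$ is a subbundle.

The scheme $Z_2$ is finite. At one of its points, the saturation of $NK$ is not horizontal, by stability. Its second fundamental form is then an isomorphism, for degree reasons. So the connection is an oper with $\det\psi=0$. There are finitely many such opers, as Mochizuki observed [Mo]: the top degree part of $\det\psi$ in the variables $H_i$ is $-\sum t_i^pH_i^p$.

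Thus $\mathcal O(Z_2)$ is a module of finite length over a polynomial ring in $n-1$ variables, with boundedly many generators and with relations of degree $O(p)$. Its zeroth Fitting ideal is generated in degree $O(p)$, so it has colength $O(p^{n-1})$ by Bézout's theorem. Hence
$$\dim_k\mathbb O_R=O(p^{n-1}).$$

*Step 4: conclusion.* Since $\mathbb O$ has $n$ variables, some nonzero polynomial of degree $O(p^{1-1/n})$ kills $R$. It is a differential operator of order $\nu=O(p^{1-1/n})$ with nonzero symbol. Choose a point of $M$ and coordinates in which the coefficient of $\partial_1^\nu$ is nonzero at that point.

For $0\ne s\in R$, let $z^{\mathbf i}$ be the lexicographically smallest monomial in its lowest order term. The equation for $s$ forces
$$i_1(i_1-1)\cdots(i_1-\nu+1)\equiv0\pmod p.$$
Also $|\mathbf i|=O(p)$, because $s$ is a section of $L^{p-1}$. There are $O(\nu p^{n-1})$ such exponents, and their number bounds $\dim R$. ∎

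## 6. Proof of Theorem 3

Let $R$ be the radical. It is an $\mathbb O$-submodule by Proposition 6.

For a line bundle $A$ on $C$, let $H^0(A)^{(p)}$ be the space of $p$-th powers of sections of $A$. Define
$$\mu_A:H^0(N^{-3}A^p)\to H^0(A)^{(p)}\otimes\mathbb T,\qquad u\mapsto\tau_C(uT).$$

**Lemma 8.** *If $m=h^0(A)>4g$, then the $m\times m$ minors of $\mu_A$ kill $R$.*

*Proof.* Fix $s\in R$, sections $u_1,\dots,u_m$ of $N^{-3}A^p$, and a basis $a_1,\dots,a_m$ of $H^0(A)$. Fix a stable rank two bundle $E_0$ with $\deg E_0+m$ odd.

Let $\tilde Q\to C^m$ be the tower of $\mathbb P^1$-bundles parametrizing chains of elementary modifications $E_0\subset\dots\subset E_m$. Let $q:\tilde Q\to\mathrm{Bun}^1$ be given by $E_m$. By (2),
$$q^*\mathcal L\cong\omega_{\tilde Q/C^m}^{1-p}\otimes N^{\boxtimes m},$$
and by §3 this isomorphism is symmetric off the diagonals. Consider the rational section
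$$\sigma=q^*s\cdot\frac{\det(u_i(x_j))}{\det(a_i(x_j))^p}\qquad\text{of }\ \omega_{\tilde Q}^{1-p}.$$
Take its trace first along the tower and then on $C^m$. The result is the value at $E_0$ of $\det(\mu_A(u_1),\dots,\mu_A(u_m))\,s$. So it suffices to show that $\tau(\sigma)=0$.

Let $Q$ parametrize the inclusions $E_0\subset E$ with cyclic quotient of length $m$. It is smooth over $C^{(m)}$, and $Q\times_{C^{(m)}}C^m$ is open in $\tilde Q$. The pullback of $\omega_Q^{1-p}$ is $\omega_{\tilde Q}^{1-p}((p-1)\Delta)$, where $\Delta$ is the union of the diagonals.

The ratio of determinants is symmetric and has a pole of order at most $p-1$ along $\Delta$. Its other poles lie over a theta divisor in $\operatorname{Pic}^mC$. So $\sigma$ descends to $Q$. On a general fibre $Q_\xi$ of $Q\to\operatorname{Pic}^mC$ it equals $q^*s\cdot\chi$, where $\chi$ is a regular section of $\omega_{Q_\xi}^{1-p}\otimes q^*\mathcal L^{-1}$.

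Identify $M$ with the moduli space for the determinant $\det E_0\otimes\xi$. As $m>4g$, stability gives $H^1(E_0^*\otimes E(-x-y))=0$ for all $E\in M$ and $x,y\in C$. So the spaces $\mathbb P\operatorname{Hom}(E_0,E)$ form a projective bundle $\mathbb P\to M$. The same vanishing shows that the maps which vanish at some point, or have generic rank one, have codimension at least two. Their complement in $\mathbb P$ is the part of $Q_\xi$ where $E$ is stable.

Hence $\chi$ extends to $\mathbb P$, and
$$\tau_{Q_\xi}(\sigma)=\tau_M(st),\qquad t=\tau_{\mathbb P/M}(\chi)\in H^0(M,\mathcal L).$$
Averaging $t$ over $G$ does not change the right side, which is therefore zero. By transitivity, $\tau(\sigma)=0$. ∎

We now verify the hypothesis of Proposition 7. Take $A_0$ of degree $4g$. Then $\mathrm{Fr}_*(N^{-3}A_0^p)$ is globally generated, because $H^1(N^{-3}A_0^p(-px))=0$ for all $x$. Let $w_i=\mu_{A_0}(u_i)$, where the $u_i$ form a basis of $H^0(N^{-3}A_0^p)$.

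Locally, $T$ and $T'$ are $\mathcal O_C$-linear combinations of the $w_i$, and each $w_i$ is such a combination of $T$ and its derivatives. By (4) and (5), the products $w_iw_j$ therefore act on $V$ through $H^0(A_0^2)^{(p)}\otimes\mathbb O$. They generate an ideal sheaf $\mathfrak i\subset\mathcal O_{C'}\otimes\mathbb O_R$, whose extension to $C$ contains $(\psi)$.

Let $b\in\mathbb O_R$ be a section of $(\psi)$. By faithful flatness it is a section of $\mathfrak i$. So it kills the homology sheaves of the Koszul complex of the $w_iw_j$ on $C'\times\operatorname{Spec}\mathbb O_R$. After a twist, this complex ends with
$$\textstyle\bigoplus A_0\to\bigoplus A_0^3\to A_0^5 .$$
Let $\sigma$ be a global section of the last term. Then $b\sigma$ lifts on each of two affine charts. After another multiplication by $b$, the difference of the two lifts comes from $\bigoplus A_0$. Since $H^1(A_0)=0$, the section $b^2\sigma$ lifts globally.

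Thus $b^2$ kills the cokernel of a matrix with $m=h^0(A_0^5)$ rows, whose columns are $w_iw_jf$ with $f\in H^0(A_0^3)^{(p)}$. By the Cauchy–Binet formula, $b^{2m}$ lies in the ideal of its $m\times m$ minors. The columns are $\mathbb T$-linear combinations of columns of $\mu_{A_0^5}$, so these minors kill $R$ by Lemma 8.

Hence $b^{2m}=0$, where $m=19g+1$ is independent of $p$. Proposition 7 now gives Theorem 3. ∎

## 7. Proof of Theorem 1

Let $F$ be a prime divisor over the complex variety $M$, with log discrepancy $a$. Put $v(t)=\operatorname{vol}(L-tF)$. We include $F$ in the data that we spread out.

Dimensions of spaces of sections with prescribed vanishing along $F$ can only increase under reduction. Each character of $G$ asymptotically accounts for the fraction $1/|G|$ of $H^0(L^{2l})$, as one sees by multiplying by fixed eigensections. If $F$ is invariant, the same holds with vanishing conditions along $F$.

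### The inequality (1)

Fix $0<\varepsilon<1$, and let $l$ be an even integer within $2$ of $(1-\varepsilon)p$. For large $p$, the trace pairing
$$H^0(L^l)\times H^0(L^{2p-2-l})\to k$$
has no left kernel. Otherwise the kernel would contain a $G$-eigenvector $s_0$. The invariant part of $s_0H^0(L^{p-1-l})$ would then lie in the radical, and its dimension is of order $p^n$. This contradicts Theorem 3.

If $t+t'>a$, then sections vanishing along $F$ to orders $tp$ and $t'p$ are orthogonal, by Lemma 2. So the dimensions of these two subspaces add up to at most $h^0(L^{2p-2-l})$. Let $p\to\infty$, then $\varepsilon\to0$ and $t'\to a-t$. This gives (1).

In particular $v(a)=0$ for every $F$, so $\alpha(M)\ge1/2$. Equality holds because $|L|\neq\emptyset$. Moreover, the expected vanishing order of $-K_M$ satisfies
$$S(F)=\frac2{L^n}\int_0^av(t)\,dt\le a.\tag{6}$$

### Strictness

By Zhuang [Zh, Corollary 4.14], $M$ is K-polystable if $S(F)<a$ for every $G$-invariant prime divisor $F$ over $M$. Since $\operatorname{Aut}M$ is finite, $M$ is then K-stable, and it is Kähler–Einstein by [CDS, Ti].

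Suppose that $F$ is invariant and that equality holds in (6). Then (1) is an equality for all $t$, so
$$v(a-\varepsilon)=v(0)-v(\varepsilon).\tag{7}$$
Let $Z\subset M$ be the centre of $F$. We compare the growth of the two sides of (7) as $\varepsilon\to0$.

**The right side is at least $c\,\varepsilon^{n-1}$, with $c>0$.** The group $G$ has no fixed point $E\in M$. Otherwise the semistable rank four bundle $\mathcal End\,E$ would contain $2^{2g}$ non-isomorphic line bundles of degree zero. So $\dim Z\ge1$.

At a smooth point of $Z$, choose analytic coordinates whose $z_n$-axis lies in $Z$. Since $\operatorname{ord}_F\le a\operatorname{mult}_Z$, a section of $L^l$ with $\operatorname{ord}_F\ge\varepsilon l$ vanishes to order at least $\varepsilon l/a$ along this axis. The bundle $L^l$ separates jets of order proportional to $l$. So for small $\varepsilon$, the number of independent conditions is at least a positive constant times $\varepsilon^{n-1}l^n$.

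**The left side is $O(\varepsilon^n)$.** We prove this in four steps.

*Step 1: turning the centre into a divisor.* Let $C^j_\circ$ be the space of $j$ distinct ordered points. Let $\mathcal H_j\to C^j_\circ\times M$ parametrize a bundle together with a line in its fibre at each point. Elementary transformation gives a smooth map $\pi'_j:\mathcal H_j\to C^j_\circ\times\mathrm{Bun}$. Let $Z_j'$ be the closure of the image of the preimage of $Z$.

Its codimension is positive for $j=0$, and it drops by at most one at each step. It is zero for large $j$, because any stable bundle maps injectively to any stable bundle of much larger degree. Fix $j$ such that $Z'=Z'_j$ is a divisor. It dominates $C^j_\circ$ and meets $C^j_\circ\times B$.

*Step 2: this divisor is not small.* For general $D\in C^j_\circ$, the fibre $Z'_D$ pulls back to a nonzero $G$-invariant effective divisor on $M$ or on $SU_C(2,\mathcal O)$. Its class is at least half the anticanonical class.

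On $M$ this is clear. On $SU_C(2,\mathcal O)$ the class group is $\mathbb Z\Theta$ and the anticanonical class is $4\Theta$ [DN]. By Beauville [Be], $H^0(\Theta)$ is the irreducible Heisenberg representation of dimension $2^g$. So $|\Theta|$ has no $G$-invariant member, and our divisor has class at least $2\Theta$.

Consequently, after reduction, the sections of $\mathcal L$ vanishing to order $(1-\varepsilon)(p-1)$ along a general $Z'_D$ form a space of dimension at most $c_1\varepsilon^np^n+o(p^n)$. Here $c_1$ is independent of $\varepsilon$.

*Step 3: vanishing of Hecke transforms.* Put
$$U=\{s\in V:\operatorname{ord}_Fs\ge(a-\varepsilon)(p-1)\},\qquad T_D=T(x_1)\cdots T(x_j).$$
We claim that for general $D=(x_1,\dots,x_j)$, the space $T_DU$ vanishes to order at least $(1-\varepsilon)(p-1)$ along $Z'_D$.

Let $\tilde F$ be the divisor over $\mathcal H_j$ obtained from $F$ by smooth base change. It has log discrepancy $a$ and dominates $Z'$. Let $z,z_2,\dots$ be coordinates on $C^j_\circ\times B$ with $Z'=\{z=0\}$, and put $e=\operatorname{ord}_{\tilde F}z\ge1$. Choose functions $y_1,\dots,y_j$ restricting to relative étale coordinates of $\tilde F\to Z'$ at the generic point. These choices are made in characteristic zero and spread out.

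The forms $dz/z$, $dz_i$, $dy_i$ are a basis of the logarithmic forms along $\tilde F$. So the derivations $\partial/\partial y_i$ do not decrease $\operatorname{ord}_{\tilde F}$. Also $dy=dy_1\wedge\dots\wedge dy_j$, as a rational section of $\omega_{\pi'_j}$, has order $(e-1)-(a-1)=e-a$.

For $s\in U$, use (2) and a local frame on the base to write $s=f\,(dy)^{1-p}$. Then $\operatorname{ord}_{\tilde F}f\ge(e-\varepsilon)(p-1)$. The same bound holds for its trace along $\pi'_j$, which is $T_Ds$ with $D$ varying. Dividing by $e$ proves the claim.

*Step 4: the Hecke transforms lose little.* If $j=0$ there is nothing to prove, so assume $j\ge1$. Let $I\subset\mathbb O$ be the ideal generated by all the values $\beta(x)$. These form a base point free system on the blow-up of $I$, which has dimension $n$. So the values at $n+1$ general points generate a reduction of $I$. By the Briançon–Skoda theorem for regular rings [LS], this reduction contains $I^{n+1}$.

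Choose $j$ such general sets of points, and let $D$ run over their product. If $T_Ds=0$ for all these $(n+1)^j$ tuples, then (4) and commutativity show that $s$ lies in
$$R'=\{s\in V:I^{j(n+1)}s=0\}.$$
By (3), an element of $\mathbb O_{R'}$ which is a section of $(\psi)$ lies in $I\mathbb O_{R'}$. So Proposition 7 applies with exponent $j(n+1)$, and $\dim R'=o(p^n)$.

Steps 2–4 give
$$\dim U\le(n+1)^jc_1\varepsilon^np^n+o(p^n).$$
On the other hand, $\dim U\ge v(a-\varepsilon)\,p^n/(n!\,|G|)-o(p^n)$. Hence $v(a-\varepsilon)=O(\varepsilon^n)$.

The two estimates contradict (7) for small $\varepsilon$. So (6) is strict for every invariant $F$, and $M$ is K-stable. Together with [AGP] for $g=2$, this proves Theorem 1. ∎
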